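\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amssymb, amsfonts, amsthm, amsmath}
\usepackage{enumerate}
\usepackage[english]{babel}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calX}{\mathcal{X}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Vol}{Vol}
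\DeclareMathOperator{\tr}{tr}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title{Entropy and Gibbs measures for Miquel dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We compute the Boltzmann entropy of Miquel dynamics, and of every dimer integrable system, in the limit of a large fundamental domain. The conserved quantities are encoded by the surface tension, a convex function on the Newton polygon $P$. We prove that the configurations of size $n$ by $n$ with surface tension close to $\sigma$ have Liouville volume roughly $\exp\big(n^2\int_P(1+\log(\det D^2\sigma-\pi^2))\big)$. We deduce the free energy and a large deviation principle for a family of invariant Gibbs measures. An equilibrium exists exactly when $P$ is K-stable. It tends to an isoradial surface tension at low temperature, and to the potential of a K\"ahler metric of constant scalar curvature at high temperature. We also obtain the exact large deviation rate for a dimer model with independent random weights.
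\end{abstract}

\section{Introduction}

Our subject is the statistical mechanics of an integrable system with two space dimensions.

Miquel dynamics acts on square grid circle patterns. In turn, the black circles and the white circles are replaced by those which Miquel's six circles theorem provides. It was proposed by Kenyon, who conjectured its integrability, and was first studied by Ramassamy~\cite{Ram}. Glutsyuk and Ramassamy~\cite{GR} treated the two by two case. Kenyon, Lam, Ramassamy and Russkikh~\cite{KLRR} and Affolter~\cite{Aff} then showed that the distances between the centers evolve like dimer weights under urban renewal. Miquel dynamics is therefore one of the integrable systems of Goncharov and Kenyon~\cite{GK}. A fundamental domain of size $n$ by $n$ carries of the order of $n^2$ conserved quantities, which are the coefficients of a spectral curve.

Once a large system is known to be integrable, one wants to know how much of its phase space corresponds to given values of the conserved quantities, and hence which values are typical. In one space dimension the answer is the thermodynamic Bethe ansatz. For the Toda lattice it was obtained by Spohn~\cite{Spohn}, with large deviations proved by Guionnet and Memin~\cite{GM}; see~\cite{Brollo} for a derivation from inverse scattering. It is the input of generalized hydrodynamics, recently justified in a dilute regime by Aggarwal and Nicoletti~\cite{AN}. In two space dimensions, kinetic equations have been proposed for gases of line solitons~\cite{BBDER}, but we know of no rigorous formula for the entropy of an interacting integrable system as a function of its conserved quantities.

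We give such a formula for all the systems of~\cite{GK}. The spectral curve is described by its surface tension $\sigma_n$, a convex function on a polygon $P$. For Miquel dynamics $P$ is a square. Here are our results.

\begin{itemize}
\item The Liouville volume of the set where $\sigma_n$ is close to a given function $\sigma$ is $e^{n^2S(\sigma)}$ to leading exponential order, where
\[
S(\sigma)=\int_P\Big(1+\log\big(\det D^2\sigma-\pi^2\big)\Big)\,dp
\]
(Theorem~\ref{thm:entropy}).
\item We weight the Liouville measure by $e^{-\beta n^2L(\sigma_n)}$, with $L(\sigma)=\int_{\partial P}\sigma\,d\mu-\int_PV\sigma\,dp$. The free energy functional $\beta L-S$ has a minimizer if and only if $(P,\mu,V)$ is K-stable. In that case $\sigma_n$ satisfies a large deviation principle and converges to a solution of an explicit fourth order equation (Theorem~\ref{thm:gibbs}).
\item As $\beta\to\infty$ the holes of the spectral curve close, as they do for isoradial weights. As $\beta\to0$, for constant $V$, the rescaled equilibrium converges to Donaldson's solution of Abreu's equation (Theorem~\ref{thm:temperature}).
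\item Independent Dirichlet weights on the square grid define a measure invariant under Miquel dynamics. Their surface tension satisfies a large deviation principle at speed $n^2$ with an explicit rate (Theorem~\ref{thm:dirichlet}).
\end{itemize}

These statements concern the conserved quantities. We do not identify the local statistics of the patterns.

Without the term $\pi^2$, the functional $L-S$ is the toric Mabuchi energy of Donaldson~\cite{Don1}, up to a constant. With this term it is the Mabuchi energy of toric generalized K\"ahler geometry, studied by Apostolov, Streets and Ustinovskiy~\cite{ASU}. The idea that stability should govern the existence of a Gibbs measure appears, for different ensembles, in the work of Berman~\cite{Berman} and of Klevtsov and Zelditch~\cite{KZ}. Our starting point is the theorem of Kenyon and Okounkov~\cite{KO} that the areas of the holes of the amoeba are coordinates on the space of spectral curves. One expects these areas to be action variables, as in one dimension~\cite{FM}, and for triangles this is contained in the work of George and Inchiostro~\cite{GI}. We derive it in general from formulas of Fock~\cite{Fock} and of Boutillier, Cimasoni and de Tili\`ere~\cite{BCdT}.

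Section~\ref{sec:curves} describes the phase space and states the results we quote. Section~\ref{sec:coordinates} expresses the Liouville measure in terms of the areas of the holes. The entropy is computed in Section~\ref{sec:entropy}. Section~\ref{sec:gibbs} is devoted to the Gibbs measures, and Section~\ref{sec:dirichlet} to independent weights.

\section{Circle patterns and spectral curves}
\label{sec:curves}

\subsection{The phase space}

Let $G$ be a bipartite graph on the torus which is minimal in the sense of~\cite{GK}, with Newton polygon $P$. Every convex lattice polygon occurs in this way. The $n$ by $n$ cover $G_n$ of $G$ is minimal, with Newton polygon $nP$. The letter $C$ denotes constants independent of $n$.

Given positive weights $\omega$ on the edges of $G_n$, let $Q(z,w)$ be the determinant of the Kasteleyn matrix twisted by the monodromies $(z,w)$. Its zero set is the \emph{spectral curve}, and the image of that set under $(\log|z|,\log|w|)$ is the \emph{amoeba}. For $B\in\R^2$, the Ronkin function $R(B)$ is the average of $\log|Q|$ over the torus $|z|=e^{B_1}$, $|w|=e^{B_2}$.

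\begin{definition}
The \emph{surface tension} of $\omega$ is the convex function
\[
\sigma_n(p)=n^{-2}\sup_{B\in\R^2}\big(np\cdot B-R(B)\big),\qquad p\in P.
\]
\end{definition}

A gauge transformation adds a constant to $\sigma_n$. A magnetic field, that is, a rescaling of $z$ and $w$, adds a linear function. The \emph{phase space} $\calX_n$ is the set of weights modulo these two operations. It is parametrized by the face weights $X_f>0$, which are the alternating products of $\omega$ around the faces and satisfy $\prod_fX_f=1$. On $\calX_n$, the function $\sigma_n$ is defined modulo affine functions.

For Miquel dynamics, $G_n$ is the quotient of $\Z^2$ by the vectors $(n,n)$ and $(n,-n)$, and $P=[0,1]^2$. Consider a circle pattern with these periods whose centers form an embedding of the dual grid with convex faces. Give each edge the distance between the two adjacent centers as its weight. By~\cite{KLRR}, all points of $\calX_n$ are obtained in this way, and Miquel dynamics acts on $\calX_n$ by urban renewals. A black step followed by a white step thus preserves the Haar measure of the group $\calX_n$, and it preserves $Q$ up to gauge and magnetic field~\cite{GK}.

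\subsection{Spectral data}

We use the following facts. The index $j$ runs over the $g$ interior lattice points of $nP$.

\begin{enumerate}[(F1)]
\item The spectral curve is a simple Harnack curve, and $\det D^2R=\pi^{-2}$ inside the amoeba~\cite{KOS,MR}. The set where $\nabla R=j$ is a hole of the amoeba, possibly reduced to a point. Let $A_j$ be its area. The Monge--Amp\`ere measure of $\sigma_n$ in the interior of $P$ is therefore
\begin{equation}
\label{eq:MA}
\MA(\sigma_n)=\pi^2\,dp+n^{-2}\sum_jA_j\delta_{j/n}.
\end{equation}

\item The points of $n^{-1}\Z^2$ cut $\partial P$ into \emph{boundary segments}. The function $\sigma_n$ is continuous on $P$ and affine on each of them. Along a side of $P$, the counterclockwise increments of $n^2\sigma_n$ are the numbers $c_\alpha$ listed in increasing order. Here $\alpha$ runs over the zig-zag paths associated with that side, and $c_\alpha$ is the logarithm of the alternating product of the weights along $\alpha$. The only relation among all these numbers is $\sum c_\alpha=0$~\cite{KO,GK}.

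We fix the magnetic field by requiring that the $c_\alpha$ sum to zero on each of two given adjacent sides. Then $c=(c_\alpha)$ maps $\calX_n$ onto a Euclidean space $E_n$ of dimension $O(n)$.

\item The level sets of $c$ have dimension $2g$. They are the symplectic leaves of a Poisson bracket for which the functions of the spectral curve commute~\cite{GK}. For a gauge invariant function $H$,
\begin{equation}
\label{eq:bracket}
\{\log X_f,H\}=\pm\sum_{e\in\partial f}\frac{\partial H}{\partial\log\omega(e)},
\end{equation}
the sign being a global convention.

\item For generic $c$, the areas $A=(A_j)$ give a diffeomorphism from the set of smooth spectral curves of the leaf onto $(0,\infty)^g$; see~\cite{KO} for triangles and~\cite{Olarte,BCdT} in general. Singular curves occupy a null subset of the leaf.

\item Fix such a smooth curve. Take the ovals around the holes as $a$-cycles, and let $\Omega$ and $\theta$ be the period matrix and the theta function. The matrix $Y=\Omega/(2\pi i)$ is real and positive definite, and we denote its columns by $Y_j$. By~\cite{Fock,BCdT}, the points of the leaf having this spectral curve are parametrized bijectively by $t\in\R^g/\Z^g$, through
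\begin{equation}
\label{eq:fock}
\omega(e)=\frac{\kappa_e}{\theta(t+\zeta_f)\,\theta(t+\zeta_{f'})}.
\end{equation}
Here $f$ and $f'$ are the faces to the left and right of $e$, oriented from white to black. In the gaseous phase of slope $j$, the edge $e$ has probability~\cite{BCdT}
\begin{equation}
\label{eq:gas}
\mathbb{P}_j(e)=\kappa_{e,j}\pm Y_j\cdot\big(\nabla\log\theta(t+\zeta_f)-\nabla\log\theta(t+\zeta_{f'})\big).
\end{equation}
The quantities $\kappa_e$, $\kappa_{e,j}$ and $\zeta_f$ do not depend on $t$, and the sign does not depend on $e$.
\end{enumerate}

\subsection{The Monge--Amp\`ere equation}

We use freely the comparison principle, the inequality $\MA(u+v)\geq\MA(u)+\MA(v)$ and the weak continuity of $\MA$; see~\cite{Figalli}. The absolutely continuous part of $\MA(\sigma)$ has density $\det D^2\sigma$, where $D^2\sigma$ is the almost everywhere defined Hessian.

Let $d(p)$ be the distance from $p$ to $\partial P$. Take a finite measure $m$ on the interior of $P$, and continuous boundary values which are convex on each side. The equation $\MA(\sigma)=m$ then has a unique continuous convex solution with these boundary values~\cite{Hart}. If $\bar\sigma$ is the convex envelope of the boundary values, Alexandrov's estimate gives
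\begin{equation}
\label{eq:alexandrov}
\bar\sigma-C\big(m(P)\,d\big)^{1/2}\leq\sigma\leq\bar\sigma.
\end{equation}
Consequently, solutions converge uniformly when the boundary values converge uniformly and the measures converge weakly with bounded mass. Finally, in two dimensions a positive lower bound on $\MA(\sigma)$ forces strict convexity, so that Caffarelli's interior regularity theory applies.

\section{Coordinates for the Liouville measure}
\label{sec:coordinates}

The \emph{Liouville measure} $\Vol_n$ on $\calX_n$ is obtained by integrating the symplectic volume of the leaves against the Lebesgue measure of $E_n$. The bracket is constant in logarithmic coordinates, so $\Vol_n$ is a Haar measure. Any measure whose density with respect to $\Vol_n$ is a function of the spectral curve is thus invariant under the dynamics.

\begin{proposition}
\label{prop:areas}
The image of $\Vol_n$ under $(c,A)$ is the Lebesgue measure on $E_n\times(0,\infty)^g$.
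\end{proposition}

\begin{proof}
Fix a generic leaf, and normalize $Q$ by its coefficient at a vertex of $nP$. Write $R(B)=j\cdot B+R_j$ on the hole $j$. We first compute the Hamiltonian field of $R_j$ along one of the tori of (F5).

The derivative of $R_j$ with respect to $\log\omega(e)$ is $\mathbb{P}_j(e)$~\cite{KOS}, minus a constant which comes from the normalization. For $e\in\partial f$, let $f_e$ be the face across $e$. Let $s_e$ be $1$ if $f$ is to the left of $e$, and $-1$ otherwise. These signs alternate around $f$. Hence \eqref{eq:fock} and \eqref{eq:gas} give
\begin{align*}
\log X_f&=\text{const}-\sum_{e\in\partial f}s_e\log\theta(t+\zeta_{f_e}),\\
\sum_{e\in\partial f}\mathbb{P}_j(e)&=\text{const}\pm Y_j\cdot\nabla_t\log X_f.
\end{align*}
By~\eqref{eq:bracket}, the Hamiltonian field of $R_j$ differs from $\pm Y_j\cdot\nabla_t$ by a vector which is constant in the coordinates $\log X_f$. Both fields are tangent to the torus. A constant vector which is everywhere tangent to a compact submanifold vanishes, so the two fields are equal.

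The torus therefore has volume $1/\det Y$ when measured with the Hamiltonian fields of the commuting functions $R_j$. It follows that the image of the symplectic volume on the space of curves is $(\det Y)^{-1}\prod_jdR_j$.

Now vary the interior coefficients of $Q$, and consider the holomorphic differential $\eta=\dot Q\,dz/(zw\,\partial_wQ)$. As in~\cite{KO},
\[
\dot A_j=\pm\oint_{a_j}\eta,\qquad\dot R_j=\pm\frac1{2\pi i}\oint_{b_j}\eta.
\]
The first formula is the derivative of $A_j=\pm\oint_{a_j}\log|w|\,d\log|z|$. The second follows by taking residues in $w$ in the average of $\dot Q/Q$. Since $\Omega$ maps $a$-periods to $b$-periods, we get $\prod_jdR_j=\det Y\prod_jdA_j$, which proves the proposition.
\end{proof}

\section{The entropy formula}
\label{sec:entropy}

For a convex function $\sigma$ on the interior of $P$, we set
\[
\nu_\sigma=\MA(\sigma)-\pi^2dp,\qquad\rho_\sigma=\det D^2\sigma-\pi^2,\qquad S(\sigma)=\int_P(1+\log\rho_\sigma)\,dp,
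\]
with $\log\rho=-\infty$ when $\rho\leq0$. We write $\|\cdot\|$ for the uniform norm on $P$ modulo affine functions.

\begin{theorem}
\label{thm:entropy}
For every continuous convex function $\sigma$ on $P$,
\[
\lim_{\epsilon\to0}\limsup_{n\to\infty}n^{-2}\log\Vol_n\big\{\|\sigma_n-\sigma\|<\epsilon\big\}=S(\sigma),
\]
and the same holds with $\liminf$.
\end{theorem}

We prove both bounds in stronger forms, which we need later. Fix an interior point $p_*$, and call $\sigma$ \emph{normalized} if $\sigma\geq\sigma(p_*)=0$. Boundary values are defined as limits along the rays from $p_*$. Let $\calC$ be the space of convex functions with integrable boundary values, modulo affine functions. We give it the topology of locally uniform convergence in the interior of $P$. For $M\geq1$, let $\calC_M$ be the set of classes having a normalized representative with $\int_{\partial P}\sigma\leq M$.

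A normalized function increases along the rays, so such a representative satisfies $\int_{\{d<\epsilon\}}\sigma\leq CM\epsilon$. Convexity then gives $\sigma\leq CMd^{-2}$ and $|\nabla\sigma|\leq CMd^{-3}$, whence
\begin{equation}
\label{eq:mass}
\MA(\sigma)\{d>\epsilon\}\leq CM^2\epsilon^{-6}.
\end{equation}
On these representatives, convergence in $\calC$ implies convergence in $L^1(P)$, and boundary integrals are lower semicontinuous. In particular $\calC_M$ is compact.

\begin{proposition}
\label{prop:upper}
On $\calC_M$, the function $S$ is upper semicontinuous and at most $C\log2M$. For every closed set $\calK\subset\calC_M$,
\[
\limsup_{n\to\infty}n^{-2}\log\Vol_n\{\sigma_n\in\calK\}\leq\max_\calK S.
\]
Moreover $\Vol_n\{\sigma_n\in\calC_M\}\leq(2M)^{Cn^2}$ for all $n$ and $M$.
\end{proposition}

\begin{proof}
Let $\phi$ be positive and continuous on the interior of $P$, and equal to a multiple of $d^7$ near $\partial P$. Set
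\[
S_\phi(\sigma)=\int\phi\,d\nu_\sigma-\int_P\log\phi\,dp.
\]
By~\eqref{eq:mass} and the weak continuity of $\MA$, this is continuous on $\calC_M$.

We claim that $S=\inf_\phi S_\phi$. The bound $S\leq S_\phi$ follows from $1+\log\rho\leq\phi\rho-\log\phi$. Conversely, consider the function which equals $d^7$ on a thin strip along $\partial P$ and a two-sided truncation of $1/\max(\rho_\sigma,0)$ elsewhere. Off the strip, modify it to be small on a null set carrying the singular part of $\nu_\sigma$. The strip contributes little by~\eqref{eq:mass}, and Lusin's theorem allows us to replace this function by a continuous one. This proves the claim. Upper semicontinuity follows, and the choice $\phi=d^7/M^2$ gives $S\leq S_\phi\leq C\log2M$.

If $\sigma_n\in\calC_M$, its normalized boundary values are at most $CMn$, because they are affine on the boundary segments. By (F2), $c$ then lies in a subset of $E_n$ of volume at most $(CMn)^{Cn}$. By~\eqref{eq:MA}, the condition $S_\phi(\sigma_n)\leq s$ reads
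\[
\sum_j\phi(j/n)A_j\leq n^2\Big(s+\int_P\log\phi\Big).
\]
Proposition~\ref{prop:areas} and the exponential Chebyshev inequality give
\begin{multline*}
\Vol_n\{\sigma_n\in\calC_M,\ S_\phi(\sigma_n)\leq s\}\\
\leq(CMn)^{Cn}\exp\Big(n^2s+n^2\int_P\log\phi-\sum_j\log\phi(j/n)\Big).
\end{multline*}
The sides of $P$ have rational slopes, so for every $\epsilon$ at most $C\epsilon n^2$ of the points $j/n$ satisfy $d<\epsilon$. The Riemann sums of $\log\phi$ therefore converge, and the right-hand side is $e^{n^2(s+o(1))}$. If $s>\max_\calK S$, finitely many of the open sets $\{S_\phi<s\}$ cover $\calK$, which gives the upper bound. The last assertion follows by taking $\phi=d^7/M^2$.
\end{proof}

\begin{proposition}
\label{prop:lower}
Let $\sigma$ be convex and Lipschitz on $P$, with $S(\sigma)>-\infty$. There are sets $\calA_n\subset\calX_n$ such that
\[
\liminf_{n\to\infty}n^{-2}\log\Vol_n(\calA_n)\geq S(\sigma),
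\]
on which suitable representatives $\sigma_n$ have the following properties. The increments of $\sigma_n$ and $\sigma$ along each boundary segment differ by at most $n^{-2}$. Uniformly over $\calA_n$, we have $\sigma_n\to\sigma$ uniformly on $P$, and $\MA(\sigma_n)\to\MA(\sigma)$ weakly as measures on $P$.
\end{proposition}

\begin{proof}
Subtract an affine function so that the boundary increments of $n^2\sigma$ form a vector of $E_n$. We let $c$ range over the unit ball around this vector, which has volume $e^{-O(n\log n)}$. Sorting does not increase uniform distances, so the increments of $\sigma_n$ are as required.

The measure $\nu_\sigma$ is positive and finite. Tile the plane with half-open squares of side $k/n$, where $k=\lfloor\sqrt n\rfloor$. For each square $D$ contained in the interior of $P$, we require that
\[
(1-1/n)\,\nu_\sigma(D)<n^{-2}\sum_{j/n\in D}A_j<\nu_\sigma(D).
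\]
For the $O(n^{3/2})$ remaining indices we require $0<A_j<1$. This defines $\calA_n$. The convergence of the measures is clear, and that of $\sigma_n$ follows from the stability of the Dirichlet problem.

Each $D$ contains $N=k^2=n^2|D|$ points $j/n$. The corresponding areas range over a set of volume
\[
\frac{(n^2\nu_\sigma(D))^N}{N!}\big(1-(1-1/n)^N\big)=\exp\Big(n^2|D|\Big(1+\log\frac{\nu_\sigma(D)}{|D|}\Big)-O(\log n)\Big).
\]
By Jensen's inequality, the main term of the exponent is at least $n^2\int_D(1+\log\rho_\sigma)$. We conclude by taking the product over the $O(n)$ squares and applying Proposition~\ref{prop:areas}.
\end{proof}

To reduce to Lipschitz functions we use the dilations
\[
\sigma^r(p)=r^{-2}\sigma\big(p_*+r(p-p_*)\big),\qquad r<1.
\]
They have the same Hessian as $\sigma$ at corresponding points, so $S(\sigma^r)\to S(\sigma)$ as $r\to1$ whenever $S(\sigma)$ is finite.

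\begin{proof}[Proof of Theorem~\ref{thm:entropy}]
The closures in $\calC$ of the balls of radius $\epsilon\leq1$ around $\sigma$ lie in a fixed $\calC_M$ and decrease to $\{\sigma\}$. Proposition~\ref{prop:upper} gives the upper bound. Since $\sigma^r\to\sigma$ uniformly, Proposition~\ref{prop:lower} applied to $\sigma^r$ gives the lower bound.
\end{proof}

We will use these bounds through the following form of Laplace's method.

\begin{corollary}
\label{cor:laplace}
Let $H:\calC\to[0,\infty]$ be finite on quadratic functions. Assume the following.
\begin{enumerate}[(H1)]
\item The sets $\{H\leq M\}$ are closed, and contained in $\calC_{CM}$ for $M\geq1$.
\item If $H(\sigma)$ and $S(\sigma)$ are finite, then for every neighborhood $\calU$ of $\sigma$ and every $\epsilon>0$, the set $\{\sigma_n\in\calU,\ H(\sigma_n)\leq H(\sigma)+\epsilon\}$ has volume at least $e^{n^2(S(\sigma)-\epsilon)}$ for large $n$.
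\end{enumerate}
Consider measures on $\calX_n$ with densities $\exp\big(-n^2(1+o(1))H(\sigma_n)+o(n^2)\big)$ with respect to $\Vol_n$, the errors being uniform. Their total masses are $\exp\big(-n^2\min(H-S)+o(n^2)\big)$. Under the normalized measures, $\sigma_n$ satisfies a large deviation principle in $\calC$ at speed $n^2$, with good rate function $H-S-\min(H-S)$.
\end{corollary}

\begin{proof}
By (H1) and Proposition~\ref{prop:upper} we have $S\leq C\log(2+H)$, so $H-S$ has compact sublevel sets. The lower bound for open sets is (H2). For the upper bound, the region $H>M$ has mass at most $\sum_{m\geq M}e^{-n^2m/2}(Cm)^{Cn^2}$, which is negligible when $M$ is a large integer. The remaining part of a closed set is compact. We cover it by finitely many small closed neighborhoods, and use the semicontinuity of $H$ and $S$ together with Proposition~\ref{prop:upper}.
\end{proof}

\section{Gibbs measures}
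\label{sec:gibbs}

\subsection{Stability and equilibrium}

Let $V$ be a smooth positive function on $P$, and let $\mu$ be a measure on $\partial P$ which is a positive multiple of length on each side. We assume that
\[
L(\sigma)=\int_{\partial P}\sigma\,d\mu-\int_PV\sigma\,dp
\]
vanishes on affine functions. Then $L(\sigma_n)$ is a conserved quantity on $\calX_n$. For $\beta>0$, the \emph{Gibbs measure} is $Z_{n,\beta}^{-1}e^{-\beta n^2L(\sigma_n)}\Vol_n$, provided that the normalizing constant $Z_{n,\beta}$ is finite. We set $\calF_\beta=\beta L-S$.

\begin{definition}
The triple $(P,\mu,V)$ is \emph{K-stable} if $L(f)>0$ for every piecewise affine convex function $f$ which is not affine.
\end{definition}

Donaldson~\cite[Propositions 5.2.2 and 5.3.1]{Don1} proved that in two dimensions K-stability implies
\begin{equation}
\label{eq:coercive}
\int_{\partial P}\sigma\leq CL(\sigma)\qquad\text{for all normalized }\sigma\in\calC.
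\end{equation}

\begin{theorem}
\label{thm:gibbs}
Let $\beta>0$.
\begin{enumerate}
\item The functional $\calF_\beta$ has a minimizer in $\calC$ if and only if $(P,\mu,V)$ is K-stable. The minimizer $\sigma_\beta$ is then unique and smooth in the interior of $P$. If $U$ is the cofactor matrix of $D^2\sigma_\beta$, then
\begin{equation}
\label{eq:state}
\sum_{k,l}U^{kl}\,\partial_k\partial_l\Big(\frac1{\det D^2\sigma_\beta-\pi^2}\Big)=-\beta V.
\end{equation}
\item In the K-stable case, $Z_{n,\beta}$ is finite and $n^{-2}\log Z_{n,\beta}\to-\calF_\beta(\sigma_\beta)$. Under the Gibbs measure, $\sigma_n$ satisfies a large deviation principle at speed $n^2$ with good rate function $\calF_\beta-\calF_\beta(\sigma_\beta)$. In particular, in probability, $\sigma_n\to\sigma_\beta$ and
\[
n^{-2}\sum_jA_j\delta_{j/n}\longrightarrow\big(\det D^2\sigma_\beta-\pi^2\big)\,dp
\]
vaguely in the interior of $P$.
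\item If $L(f)<0$ for some piecewise affine convex $f$, then $Z_{n,\beta}=\infty$ for all large $n$.
\end{enumerate}
\end{theorem}

Equation~\eqref{eq:state} plays the role of the thermodynamic Bethe ansatz equation. The proof uses the following lemma, which is proved in the next subsection.

\begin{lemma}
\label{lem:smooth}
If $\calF_\beta$ has a minimizer, then it has one which is smooth in the interior of $P$ and solves~\eqref{eq:state}.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:gibbs}]
Assume K-stability. Then $H=\beta L$ satisfies (H1), by~\eqref{eq:coercive} and the lower semicontinuity of $L$ on $\calC_M$. It satisfies (H2) by Proposition~\ref{prop:lower}, since $L(\sigma^r)\to L(\sigma)$ by monotone convergence. The last bound of Proposition~\ref{prop:upper} shows that $Z_{n,\beta}$ is finite. Corollary~\ref{cor:laplace} gives the existence of a minimizer, the free energy and the large deviation principle.

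Let $\sigma_\beta$ be the minimizer of Lemma~\ref{lem:smooth}, and let $\sigma$ be another one. The function $\log(\det N-\pi^2)$ is strictly concave on the positive matrices $N$ with $\det N>\pi^2$, because it is an increasing concave function of $\log\det N$. Hence $D^2\sigma=D^2\sigma_\beta$ almost everywhere. The distributional Hessian of $f=\sigma-\sigma_\beta$ is then the singular part of that of $\sigma$, so $f$ is convex. It satisfies $L(f)=0$, so it is affine by~\eqref{eq:coercive}. This proves uniqueness and completes the second statement.

Now assume that $L(f)\leq0$ for some piecewise affine convex $f$ which is not affine, and that a minimizer exists. Let $\sigma$ be a smooth one. Since $S(\sigma+f)=S(\sigma)$, the function $\sigma+f$ is a minimizer as well. Take a disk in the interior of $P$ on which $f$ is not affine. On this disk, replace $\sigma+f$ by the function with the same boundary values and with Monge--Amp\`ere measure $\MA(\sigma)$. The replacement is at least $\sigma+f$ by comparison, so the resulting function on $P$ is convex. The replacement is also smooth, so it differs from $\sigma+f$. We have decreased $L$ without changing $S$, which is a contradiction.

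Finally assume that $L(f)<0$. Let $f_n$ be the convex envelope of the restriction of $f$ to $P\cap n^{-1}\Z^2$, and fix $n$ so large that $L(f_n)<0$. The measure $\MA(f_n)$ is carried by the points $j/n$. For $t>0$, let $c$ be within distance $1$ of the boundary increments of $n^2tf_n$, taken modulo affine functions. Let each $A_j$ exceed $n^2\MA(tf_n)\{j/n\}$ by less than $1$. This defines a set whose volume does not depend on $t$. On it, $\|\sigma_n-tf_n\|$ is bounded independently of $t$, by comparison and~\eqref{eq:alexandrov}. Letting $t\to\infty$ gives $Z_{n,\beta}=\infty$.
\end{proof}

\subsection{The equation of state}

Let $U$ be a smooth positive divergence-free matrix field on the interior of $P$, with $\det U\geq\pi^2$. For bounded smooth $\psi$, the problem
\[
\tr(UD^2f)=-\psi,\qquad f|_{\partial P}=0
\]
has a unique solution $f=\calG\psi$, and
\begin{equation}
\label{eq:green}
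|\calG\psi|\leq Cd^{1/2}\sup|\psi|,
\end{equation}
where $C$ depends only on $P$. Indeed, the function $b$ with $\det D^2b=1$ and $b|_{\partial P}=0$ satisfies $\tr(UD^2b)\geq2\pi$ and $|b|\leq Cd^{1/2}$. It serves as a barrier when we exhaust $P$ by smooth domains. The operator is in divergence form, so the same exhaustion shows that $\calG$ is symmetric.

\begin{proof}[Proof of Lemma~\ref{lem:smooth}]
We build a minimizing sequence of smooth functions and prove interior estimates for it.

\emph{Step 1.} Let $\sigma$ be a normalized minimizer, and fix $r\in(1/2,1)$ and $\epsilon>0$. Take a smooth partition of unity $\chi_i(p)=\chi(p/\epsilon-i)$, $i\in\Z^2$, with $\chi\geq0$ compactly supported. Keep the indices for which $m_i=\int_P\chi_i>0$. For a vector $y$ with positive entries, let $\sigma_y$ have the boundary values of $\sigma^r$ and satisfy
\[
\det D^2\sigma_y=\pi^2+\sum_iy_i\chi_i.
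\]
It is smooth in the interior. By the concavity of the logarithm,
\[
\Phi(y):=\beta L(\sigma_y)-\sum_im_i(1+\log y_i)\geq\calF_\beta(\sigma_y).
\]
Let $\bar\sigma$ be the convex envelope of the boundary values, and set $I=\int_P(\bar\sigma-\sigma_y)\geq0$. Uniformly in $r$ and $\epsilon$, we have $L(\sigma_y)\geq I/C-C$ and $\sigma_y\in\calC_{C(1+I)}$. By Proposition~\ref{prop:upper}, an upper bound on $\Phi$ therefore confines $\sigma_y$ to some $\calC_M$. For fixed $\epsilon$, it then bounds the $y_i$ from above by~\eqref{eq:mass}, and hence also from below. Thus $\Phi$ attains its minimum.

For the choice $y_i=m_i^{-1}\int\chi_i\,d\nu_{\sigma^r}$, Jensen's inequality gives $\sum m_i(1+\log y_i)\geq S(\sigma^r)$, and $\sigma_y\to\sigma^r$ uniformly as $\epsilon\to0$. So we can let $r\to1$ and $\epsilon\to0$ in such a way that the minimizers of $\Phi$ give a minimizing sequence for $\calF_\beta$ inside a fixed $\calC_M$. Its limit points minimize $\calF_\beta$.

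\emph{Step 2.} Let $y$ minimize $\Phi$, and let $U$ be the cofactor matrix of $D^2\sigma_y$. Increase $y_i$ by $t$, and write $\sigma_y-tf_t$ for the new solution and $U_t$ for its cofactor matrix. The determinant is quadratic, so
\[
\tr\Big(\frac{U+U_t}2D^2f_t\Big)=-\chi_i,\qquad f_t|_{\partial P}=0.
\]
By~\eqref{eq:green} and interior estimates, $f_t\to\calG\chi_i$ uniformly as $t\to0$. Set $h=\beta\calG V$. By the symmetry of $\calG$, the equation $\partial\Phi/\partial y_i=0$ becomes
\begin{equation}
\label{eq:EL}
\frac1{y_i}=\frac1{m_i}\int_P\chi_ih,\qquad\text{where }\tr(UD^2h)=-\beta V.
\end{equation}

\emph{Step 3.} We have $0<h\leq C$ by~\eqref{eq:green}. We now bound $h$ from below on compact sets, uniformly along the sequence. Let $\psi$ be a cutoff function. Multiplying the equation for $h$ by $\psi^2/h$ and using the Cauchy--Schwarz inequality, we get
\[
\beta\int\frac{V\psi^2}h+\frac12\int\psi^2\langle U\nabla\log h,\nabla\log h\rangle\leq2\int\langle U\nabla\psi,\nabla\psi\rangle.
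\]
The function $\tr U=\Delta\sigma_y$ is bounded in $L^1_{\rm loc}$, because $\sigma_y\in\calC_M$. So is $\tr U^{-1}\leq\pi^{-2}\tr U$. A second use of Cauchy--Schwarz shows that $\log h$ is bounded in $W^{1,1}_{\rm loc}$. By Fubini's theorem, any given compact set is then surrounded by a homothetic copy of $\partial P$ on which $|\log h|\leq C$. The minimum principle gives $h\geq e^{-C}$ inside that curve.

By~\eqref{eq:EL}, $\det D^2\sigma_y$ is now locally bounded between two positive constants. The theorem of Caffarelli and Guti\'errez~\cite{CG}, in its version with bounded right-hand side~\cite{Le}, gives uniform local H\"older bounds for $h$. Through~\eqref{eq:EL} they pass to $\sum y_i\chi_i$. Caffarelli's estimates and Schauder's then bound $\sigma_y$ and $h$ in $C^{2,\gamma}_{\rm loc}$ for some $\gamma>0$. In the limit we obtain a minimizer with $\det D^2\sigma=\pi^2+1/h$ and $\tr(UD^2h)=-\beta V$. This is~\eqref{eq:state}, and smoothness follows by iterating the estimates.
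\end{proof}

\begin{remark}
Let $N$ be the Hermitian matrix $D^2\sigma+i\pi\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Then $\rho_\sigma=\det N$, and~\eqref{eq:state} reads $-\sum\partial_k\partial_l(N^{-1})_{kl}=\beta V$. The left-hand side is the scalar curvature of a toric generalized K\"ahler structure~\cite{ASU}. We make no claim about the boundary regularity of $\sigma_\beta$.
\end{remark}

\subsection{Low and high temperature}

Assume that $(P,\mu,V)$ is K-stable. When $V$ is constant, Donaldson~\cite{Don2} proved that Abreu's equation $-\sum\partial_k\partial_l\big((D^2u)^{-1}\big)_{kl}=V$ has a solution $u$ which is smooth in the interior and satisfies Guillemin's boundary conditions for $\mu$. If $P$ is a Delzant polygon and $\mu$ is the lattice length, $u$ is the symplectic potential of a K\"ahler metric of constant scalar curvature on the toric surface of $P$.

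\begin{theorem}
\label{thm:temperature}
As $\beta\to\infty$, $\sigma_\beta$ converges in $\calC$ to the unique minimizer of $L$ under the constraint $\MA(\sigma)\geq\pi^2dp$, and this minimizer satisfies $\MA(\sigma)=\pi^2dp$. If $V$ is constant, then $\beta\sigma_\beta$ converges in $\calC$ to $u$ as $\beta\to0$.
\end{theorem}

\begin{proof}
If $\sigma$ satisfies the constraint, then $\tau=\sigma+\epsilon|p|^2$ has finite entropy, and
\[
L(\sigma_\beta)\leq L(\tau)+\beta^{-1}\big(S(\sigma_\beta)-S(\tau)\big).
\]
Since $S\leq C\log(2+L)$, the functions $\sigma_\beta$ stay in some $\calC_M$ as $\beta\to\infty$, and their limit points minimize $L$ under the constraint. The replacement on a disk used for Theorem~\ref{thm:gibbs} shows that any such minimizer has $\MA(\sigma)=\pi^2dp$, so it is smooth. This also applies to the average of two minimizers, which forces their Hessians to agree.

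Next, $\beta\sigma_\beta$ minimizes
\[
\calM_\beta(v)=L(v)-\int_P\log\big(\det D^2v-\pi^2\beta^2\big).
\]
Therefore
\[
\calM_0(\beta\sigma_\beta)\leq\calM_\beta(\beta\sigma_\beta)\leq\calM_\beta\big(u+\pi\beta|p|^2/2\big)\leq\calM_0(u)+O(\beta).
\]
The function $u$ minimizes $\calM_0$ among smooth competitors~\cite[Section 3.3]{Don1}, and hence on $\calC$ by dilation and convolution. The arguments given for $\calF_\beta$, with $\pi$ replaced by $0$, show that $\calM_0$ has compact sublevel sets and no other minimizer. The convergence follows.
\end{proof}

\begin{remark}
Spectral curves without holes are those of isoradial weights~\cite{KO}. For Miquel dynamics, the ground states are thus described by the isoradial patterns, which are periodic points by~\cite{Ram}. In this case we may take $P=[0,1]^2$, with $\mu$ the length and $V=4$. Integration by parts gives $L(f)=\sum_k\int_Pp_k(1-p_k)\,\partial_k^2f$, so this triple is K-stable. The high temperature limit is
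\[
u(p)=\sum_{k=1}^2\big(p_k\log p_k+(1-p_k)\log(1-p_k)\big),
\]
the potential of a product of two round spheres.
\end{remark}

\section{The case of independent weights}
\label{sec:dirichlet}

We return to the square grid. Index the vertices of each color by $(\Z/n\Z)^2$, in such a way that the white vertex $x$ is adjacent to the black vertices $x+v_k$. Here $v_0=0$, $v_1=(1,0)$, $v_2=(0,1)$ and $v_3=(1,1)$ are the corners of $P$.

Fix $\alpha_1,\alpha_2,\alpha_3>0$. Give weight $1$ to the edges of type $v_0$, and weight $q_k(x)$ to the edge of type $v_k$ at $x$. The vectors $(q_1,q_2,q_3)(x)$ are independent, with the Dirichlet law of parameters $(\alpha_1,\alpha_2,\alpha_3)$. This is a relative of the Gamma-disordered model of Duits and Van Peski~\cite{DVP}.

Let $\xi=\sum_k\alpha_kv_k$. For bounded $\sigma\in\calC$, which is automatically continuous on the polygon $P$, we set
\[
L_\alpha(\sigma)=\sum_{k=1}^3\alpha_k\big(\sigma(v_k)-\sigma(0)\big)-\partial_\xi\sigma(0),
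\]
where $\partial_\xi$ is the one-sided directional derivative. For unbounded $\sigma$ we set $L_\alpha(\sigma)=\infty$.

\begin{theorem}
\label{thm:dirichlet}
The law of the face weights is invariant under Miquel dynamics. Under this law, $\sigma_n$ satisfies a large deviation principle in $\calC$ at speed $n^2$, with good rate function $L_\alpha-S-\min(L_\alpha-S)$.
\end{theorem}

\begin{proof}
\emph{Step 1: the density.} Any weights can be gauged so that the edges of type $v_0$ have weight $1$. The other weights then form an irreducible nonnegative matrix $W$ indexed by $(\Z/n\Z)^2$, defined up to diagonal conjugation, and $Q(z,w)=\det(\mathrm{Id}-W(z,w))$.

Let $\lambda(B)$ be the Perron eigenvalue of $W(e^{B_1},e^{B_2})$. The convex set $\{\lambda<1\}$ misses the amoeba, and its boundary $\Gamma$ lies in the amoeba. It is thus the component of the complement on which $\nabla R=0$.

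By the Perron--Frobenius theorem, every $W$ is conjugate to $\lambda q$ for a unique stochastic matrix $q$. So stochastic matrices correspond bijectively to pairs $(X,B)$ with $X\in\calX_n$ and $B\in\Gamma$.

To compute the Jacobian, write $W(x,x')=\lambda e^{\ell(x)-\ell(x')}q(x,x')$. Averaging $d\log W(x,\cdot)$ against $q(x,\cdot)$ removes the variation of $q$ and leaves $d\log\lambda+((\mathrm{Id}-q)\,d\ell)(x)$. By the matrix-tree theorem, the Haar measure on weights modulo gauge is therefore a constant multiple of
\[
J\,d\log\lambda\,\prod_x\frac{dq_1(x)\,dq_2(x)}{q_1(x)q_2(x)q_3(x)}.
\]
Here $J=\frac{d}{ds}\det(s-q)|_{s=1}$ is the total weight of the rooted spanning trees. The same Haar measure is a multiple of $\Vol_n\otimes\,dB$. Hence the density of the law of $X$ with respect to $\Vol_n$ is proportional to
\begin{equation}
\label{eq:density}
\int_\Gamma\frac{e^{-T}}{J\,|\nabla\log\lambda|}\,|dB|,\qquad T=-\sum_{x,k}\alpha_k\log q_k(x).
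\end{equation}

The denominator equals $|\nabla_BQ(e^{B_1},e^{B_2})|$. The products $\prod_xq_k(x)$ are, up to sign, corner coefficients of $Q$ in the field $B$, so
\[
T=n^2\sum_k\alpha_k\big(\sigma_n(v_k)-\sigma_n(0)\big)-n\,\xi\cdot B.
\]
Thus~\eqref{eq:density} depends only on the spectral curve, which proves the invariance. By Legendre duality $\sup_\Gamma\xi\cdot B=n\,\partial_\xi\sigma_n(0)$, so that $\inf_\Gamma T=n^2L_\alpha(\sigma_n)$.

\emph{Step 2: estimates.} The vector $n\nabla\log\lambda$ is the mean step of the stationary chain $q$, so its norm lies between $1/2$ and $2$.

Draw one outgoing step at each vertex, independently and according to $q$. The weight of the trees with a given root is the probability that all vertices lead to that root. Hence $J\leq n^2$. Now fix a row and a column. Suppose that all the steps drawn in the row are $v_1$, and that all the other steps drawn in the column are $v_2$. Every directed cycle meets the row or the column, so all vertices then lead to their intersection. Choosing the best row and the best column gives $J\geq e^{-CT/n}$.

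The function $T$ is $Cn$-Lipschitz in $B$. Up to a constant, each coordinate of $B$ is a sum of terms $\log q_k(x)$ along a row or a column. So the part of the convex curve $\Gamma$ where $T\leq s$ has length at most $Cs$. These estimates show that~\eqref{eq:density} equals
\[
\exp\big(-n^2(1+O(1/n))L_\alpha(\sigma_n)+O(\log n)\big).
\]
It remains to check the hypotheses of Corollary~\ref{cor:laplace} for $H=L_\alpha$.

\emph{Step 3: hypothesis (H1).} If $L_\alpha(\sigma)$ is finite, we can subtract a supporting affine function at $0$ so that
\begin{equation}
\label{eq:corner}
\sigma\geq\sigma(0)=0,\qquad\partial_\xi\sigma(0)=0.
\end{equation}
Then $L_\alpha(\sigma)=\sum\alpha_k\sigma(v_k)$, and convexity gives $0\leq\sigma\leq CL_\alpha(\sigma)|p|$. This proves the inclusion in (H1). A limit of such functions with $L_\alpha\leq M$ is nonnegative and vanishes at $0$, so it satisfies $\partial_\xi\sigma(0)\geq0$. The values at the corners can only drop in the limit. Hence $\{L_\alpha\leq M\}$ is closed.

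\emph{Step 4: hypothesis (H2).} Take $p_*$ on the ray spanned by $\xi$. Then $\partial_\xi\sigma^r(0)\geq r^{-1}\partial_\xi\sigma(0)$, so $\limsup_{r\to1}L_\alpha(\sigma^r)\leq L_\alpha(\sigma)$. We may thus assume that $\sigma$ is Lipschitz and satisfies~\eqref{eq:corner}. Take the sets $\calA_n$ of Proposition~\ref{prop:lower}, with representatives such that $\sigma_n(0)=0$. The corner values converge, so we only need to show that $\liminf\partial_\xi\sigma_n(0)\geq0$ uniformly on $\calA_n$.

Let $P_\epsilon$ be the triangle $P\cap\{p_1+p_2\leq\epsilon\}$. On its two legs $\sigma_n\geq-|p|/n$, and on its third side $\sigma_n\geq-o(1)$. So there are numbers $\eta_n\to0$ such that $f=\sigma_n+\eta_n(p_1+p_2)$ is nonnegative on $\partial P_\epsilon$.

Suppose that $f(p)=-s<0$ at an interior point of $P_\epsilon$. Then the subgradients of $f$ in $P_\epsilon$ cover the open triangle with vertices $0$, $(-s/p_1,0)$ and $(0,-s/p_2)$. Hence $s^2\leq2p_1p_2\MA(\sigma_n)(P_\epsilon)$. Letting $p\to0$ along $\xi$, we get
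\[
\partial_\xi\sigma_n(0)\geq-C\eta_n-C\big(\MA(\sigma_n)(P_\epsilon)\big)^{1/2}.
\]
The right-hand side tends to $0$ as $n\to\infty$ and then $\epsilon\to0$, because $\MA(\sigma)$ is a finite measure on the interior of $P$. This proves (H2), and the theorem follows from Corollary~\ref{cor:laplace}.
\end{proof}

\end{document}
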